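\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title[Minimal model program]
{Minimal model program for Noetherian surfaces and excellent threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\NE}{\overline{\operatorname{NE}}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbf{B}^0}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.} }

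\begin{document}

\begin{abstract}
We extend Tanaka's minimal model program for excellent surfaces in two
directions. For surfaces, we allow any Noetherian base and a larger class of
singularities. For log canonical threefolds over positive-dimensional excellent
bases with arbitrary positive residue characteristics, such as $\Spec\Z$,
we prove that the program exists, always terminates, and satisfies abundance.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Minimal models of regular two-dimensional schemes go back to Shafarevich and
Lichtenbaum. Tanaka \cite[Theorem 1.1]{Tan18} proved the minimal model program
(MMP) for surface pairs that are quasi-projective over a regular excellent
scheme and are either log canonical, or $\Q$-factorial with coefficients in
$[0,1]$. For threefolds over positive-dimensional excellent bases, the MMP was
later obtained for $\Q$-factorial dlt pairs in residue characteristic $p>5$
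\cite{BMP}, and for $p=5$ over Dedekind schemes \cite{XX}.

In this paper we remove excellence in dimension two, and we prove the log
canonical case in dimension three for all $p>0$. Call a singular closed point
$x$ of a normal surface {\em inert} for $(X,\Delta)$ if $x\notin\Supp\Delta$,
the ring $\widehat\MO_{X,x}$ is normal, and every exceptional curve on its
minimal resolution has numerical log discrepancy at most zero.

\begin{thm}[Theorems \ref{t-surface}, \ref{t-abundance}, \ref{t-steps},
\ref{t-term}]\label{main}
Let $\pi:X\to T$ be a projective morphism from an integral normal scheme to a
Noetherian scheme, and let $\Delta$ be an $\R$-divisor with
$0\le\Delta\le1$. Suppose that we are in one of the following cases.
\begin{enumerate}
\item[(D2)] $\dim X=2$, and each closed point of $X$ is $\Q$-factorial or inert.
\item[(D3)] $\dim X=3$, $T$ is of finite type over a regular excellent scheme
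of finite dimension, $(X,\Delta)$ is log canonical, $\dim\pi(X)\ge1$, and
$\dim X_\Q\le2$.
\end{enumerate}
Then there is a finite sequence of steps of a $(K_X+\Delta)$-MMP over $T$
$$(X,\Delta)=(X_0,\Delta_0)\dashrightarrow\cdots\dashrightarrow
(X_n,\Delta_n)=(X^\dagger,\Delta^\dagger)$$
with the following properties.
\begin{enumerate}
\item Each $X_i$ is normal and projective over $T$, and $(X_i,\Delta_i)$
satisfies the same condition, {\em (D2)} or {\em (D3)}, as $(X,\Delta)$.
\item Either
\begin{enumerate}
\item $K_{X^\dagger}+\Delta^\dagger$ is nef over $T$, or
\item there is a contraction $X^\dagger\to Z$ onto a projective $T$-scheme
such that $\dim Z<\dim X$, $\rho(X^\dagger/Z)=1$, and
$K_{X^\dagger}+\Delta^\dagger$ is negative on the contracted curves.
\end{enumerate}
\end{enumerate}
In case {\em (D2)}, each step contracts one curve to a $\Q$-factorial point and
lowers the Picard number by one. In case {\em (D3)}, any negative extremal ray
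may be chosen at each step, every sequence of steps is finite, and the divisor
in {\em (a)} is semi-ample over $T$ if $\Delta$ is a $\Q$-divisor.
\end{thm}

Here $X_\Q=X\times_\Z\Q$. The last condition in (D3) says that points of
codimension three have positive residue characteristic. Their residue fields
may be imperfect. In particular, (D3) includes all log canonical threefolds
that are flat and projective over $\Z$, without inverting $2$ or $3$.

\begin{rem}
In case (D2) we assume neither a resolution nor a dualising complex. The numbers
$K_X\cdot C$ are still defined (Definition~\ref{d-degree}), and the theorem is
stated in terms of them. This case contains both cases of
\cite[Theorem 1.1]{Tan18} (Remark~\ref{r-contains}). If algebraic spaces are
allowed, no condition on the points is needed (Theorem~\ref{t-spaces}).

Our three-dimensional result does not cover every excellent base. We do not
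treat the cases $\dim\pi(X)=0$ and $\dim X_\Q=3$.
\end{rem}

\subsection{Proof of Theorem~\ref{main}}

For surfaces, we compute intersection numbers after completing the base and
normalising. Duality gives $H^1(\MO_{mC})=0$ for the curves $C$ to be
contracted, and Castelnuovo's argument then works on $X$ itself.

For threefolds, we first need pl-flips. By \cite{BMP}, they exist when the
boundary surface is globally $+$-regular, which can fail for small $p$.
Suppose that a pl-flip does not exist. We extract a divisor $E$ and play a
two-ray game, which produces another pl-flip, now on $E$, that does not exist.
We attach two numbers satisfying the ascending chain condition (ACC) to each
such problem. For a suitable $E$, they increase strictly in the lexicographic
order, which gives a contradiction.

Next we prove abundance using only pl steps. The main point is to find a model
whose closed fibre lies in the reduced boundary. Log canonical contractions
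and flips follow. For termination, we show that flips occur over only finitely
many points of $T$.

\subsection{Related results}

Over algebraically closed fields, normal surfaces beyond the two classes of
\cite{Tan18} were treated by Sakai \cite{Sak} and Fujino \cite{Fuj21}; see
\cite{EM} for abundance. Our contraction argument builds on Lipman \cite{Lip}.

For threefolds, the semi-stable MMP and certain birational MMPs are known in
all characteristics \cite{HWa,TY}. The log canonical MMP over perfect fields
of characteristic $p>5$ is in \cite{Wal,HNT}. In mixed characteristic with
$p>5$, termination for dlt pairs is due to Stigant \cite{Sti}, and abundance
for klt pairs to Bernasconi--Brivio--Stigant \cite{BBS}. Excellent
$\Q$-schemes are treated in \cite{LM}.

The construction of flips by complements and a two-ray game is due to Shokurov
\cite{Sho}. Hacon--Witaszek \cite{HWb} and Xie--Xue \cite{XX} used it for $p=5$
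with $6$-complements. Subsections \ref{ss-last} and \ref{ss-induction} replace
that input. Our abundance proof follows the pattern of \cite{Kee,Wal,BBS} in
first constructing a morphism to an algebraic space.

\section{Preliminaries}

\subsection{Notation}

\begin{itemize}
\item Our terminology follows \cite{Kol13,Tan18}. A morphism is
{\em projective} if it is proper and has a relatively ample invertible sheaf.
Positivity is relative to the base in use, and is tested on curves over closed
points.
\item We write $F^n$ for the normalisation of $F$, and $a(E;X,\Delta)$ for the
log discrepancy. A divisor and its strict transforms usually share a name.
\item A {\em threefold} is an integral normal scheme $X$ of dimension three
with $\dim X_\Q\le2$, separated and of finite type over a regular excellent
scheme of finite dimension. Except in Lemma~\ref{l-hensel} and
Section~\ref{s-surface}, surfaces are also of finite type over such a base.
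\item For a projective morphism $\pi:X\to T$ from a threefold, the
{\em local case} means that $T$ is local, $\dim T\ge1$ and
$\pi_*\MO_X=\MO_T$. The residue characteristic of $T$ is then positive.
Localising at a non-closed point of $T$ makes $\dim X\le2$.
\item Let $(X,\Delta)$ be $\Q$-factorial and dlt. A $(K_X+\Delta)$-negative
extremal ray, or the corresponding step, is {\em pl} if some component of
$\lfloor\Delta\rfloor$ is negative on it.
\end{itemize}

\subsection{Known results}

Projective log resolutions exist in dimension at most three \cite{CP,CJS}; see
\cite[Section 2]{BMP}. For excellent surfaces we use the MMP of \cite{Tan18},
inversion of adjunction \cite[Theorem 5.1]{Tan18}, and the
{\em connectedness theorem} \cite[Theorem 5.2]{Tan18}. The last says that if
$-(K+\Delta)$ is nef and big for a contraction, then the non-klt locus meets
each fibre in a connected or empty set.

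For a nef invertible sheaf $L$, let $\mathbb E(L)$ be the union of the integral
closed subschemes on which $L$ is not big. We call $L$ {\em EWM} if some
morphism to a proper algebraic space contracts exactly these subschemes.

\begin{thm}\label{k-sa}
Let $L$ be a nef invertible sheaf on a scheme $X$ that is projective over an
excellent scheme $T$.
\begin{enumerate}
\item $L$ is semi-ample if it is so on $X_\Q$ and on every fibre of positive
characteristic {\em \cite[Theorem 1.2]{Wit24}}.
\item $L$ is semi-ample (resp.\ EWM) if it is so on $\mathbb E(L)$ and on
$X_\Q$ {\em \cite{Kee,Wit22}}.
\item Over a field of positive characteristic, semi-ampleness can be checked
after a finite universal homeomorphism {\em \cite[Lemma 1.4]{Kee}}.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{Fuj84,Tan20,Pos}]\label{k-slc}
Let $(F,\Theta)$ be a projective surface pair over a field, with $\Theta$ a
$\Q$-divisor. Assume that it is lc, or that it is slc and the characteristic is
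positive. If $K_F+\Theta$ is nef, then it is semi-ample.
\end{thm}

Let $Y$ be normal, integral and projective over a complete local ring of
positive residue characteristic, and let $L$ be a $\Q$-Cartier $\Q$-divisor.
Let $\BB(Y,L)\subset H^0(K_Y+\lceil L\rceil)$ consist of the sections that are
traces of sections of $K_{Y'}+\lceil L_{Y'}\rceil$ for every normal alteration
$Y'\to Y$. Finite covers give the same module \cite[Section 4]{BMP}.

\begin{thm}[\cite{BMP}]\label{k-plus}
Over such a complete local ring, the following hold.
\begin{enumerate}
\item Let $L$ be ample and let $F\not\subset\Supp L$ be a $\Q$-Cartier prime
divisor. Every element of $\BB(F^n,L|_{F^n})$ is the residue of a section of
$K_Y+F+\lceil L\rceil$ which lies in $\BB(Y,L+\epsilon F)$ for all rational
$0<\epsilon\le1$.
\item Suppose that $-(K_Y+F+\Theta)$ is big and semi-ample, and that
$(F^n,\Diff\Theta)$ is globally $+$-regular. Then so is
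$(Y,(1-\epsilon)F+\Theta)$ for $0<\epsilon\le1$.
\item Let $X\to Z$ be a small projective contraction of threefolds with $Z$
complete local with infinite residue field. Let $(X,S+B)$ be plt, with $-S$
ample and $K_X+S+B\sim_\Q bS$ for some $b>0$. If
$(S^n,\Diff B+\epsilon G)$ is globally $+$-regular for every $G\ge0$ and
$0<\epsilon\ll1$, then the flip exists.
\end{enumerate}
\end{thm}

Part (1) is \cite[Theorem 7.2]{BMP} applied on a resolution
(cf.\ \cite[Section 4]{XX}). Part (2) is \cite[Corollary 7.5]{BMP}, and (3) is
\cite[Corollary 7.9, Theorem 8.25]{BMP}. Global $+$-regularity is preserved by
decreasing the boundary, by birational push-forward, and by crepant pull-back
with effective boundary \cite[Section 6]{BMP}.

\begin{thm}[{\cite[Theorems 9.7, 9.8]{BMP}}]\label{k-term}
In an MMP for a $\Q$-factorial dlt threefold $(X,\Delta)$, the flipping loci are
eventually disjoint from $\lfloor\Delta\rfloor$. In particular, sequences of pl
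steps are finite. If all $\Q$-factorial klt pairs birational to $X$ have
terminalisations, the flipping loci are eventually disjoint from $\Supp\Delta$.
\end{thm}

\begin{rem}[Generic members]\label{r-generic}
Let $(R,\mathfrak m)$ be the local base ring and let $R'$ be the localisation
of $R[t_1,\dots,t_n]$ at the prime generated by $\mathfrak m$. This base change
is regular and faithfully flat. It preserves our singularity conditions and
creates no new divisor classes. Semi-ampleness and finite generation descend
along it.

If sections $s_i$ generate an invertible sheaf on a log resolution, the
divisor $\sum t_is_i=0$ is regular and transversal to all strata. Indeed, over
each stratum it is a localisation of a vector bundle. By using several such
divisors, we may add any semi-ample $\Q$-divisor class to the boundary of an
lc or plt pair without changing its type.
\end{rem}

\begin{rem}[Adjunction]\label{r-adj}
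(1) Let $(X,\Delta)$ be an lc threefold and let $F\le\lfloor\Delta\rfloor$ be a
reduced $\Q$-Cartier divisor. Adjunction gives an slc pair on the
$S_2$-ification $F'$ of $F$, and $F'=F^n$ if $(X,F)$ is plt
\cite[Theorem 2.31, Section 4.1]{Kol13}. The map $F'\to F$ is a universal
homeomorphism. Indeed, at a point of codimension three, the punctured strict
henselisation of $F$ is connected by Grothendieck's connectedness theorem.
This argument is due to Koll\'ar; see \cite[Lemma 2.1]{HWc}.

(2) Let $(X,F_1+F_2+\Delta)$ be lc, and let $\eta$ be the generic point of a
component $\Gamma$ of $F_1\cap F_2$ of codimension two. Then $\Delta=0$ near
$\eta$, and the $F_i$ are regular there. The minimal resolution over $\eta$ is
a chain of lc places joining $F_1$ to $F_2$. The local class group is cyclic
of some order $k$ and is generated by either $F_i$. Each $F_i$ restricts to
$\frac1k\Gamma$ on the other. The two ways of taking residues define the same
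different on $\Gamma^n$. See \cite[Sections 3.3, 4.1, 4.2]{Kol13}.
\end{rem}

\subsection{Lemmas on surfaces}

The first lemma is proved as in \cite[Section 6.7]{BLR}.

\begin{lem}\label{l-hensel}
Let $X\to T$ be a projective contraction from a normal surface to a henselian
Noetherian local scheme of positive dimension. Take a set of curves in the
closed fibre, not all of them if $\dim T=1$. Then there is a birational
contraction of exactly these curves onto a projective $T$-scheme.
\end{lem}

\begin{proof}
On each remaining curve choose a point lying on no other curve of the fibre,
and a local function with an isolated zero on the fibre there. As $T$ is
henselian, these functions define an effective Cartier divisor $H$ that is
finite over $T$ and meets exactly the remaining curves. The maps
$H^1(X,(m-1)H)\to H^1(X,mH)$ are surjective, hence bijective for $m\gg0$.
Thus sections lift from $H$, and $mH$ is free.
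\end{proof}

\begin{cor}\label{c-abund2}
Let $(X,\Delta)$ be an lc surface with $\Q$-boundary, projective over $T$.
If $L=K_X+\Delta$ is nef, then it is semi-ample.
\end{cor}

\begin{proof}
By Theorem~\ref{k-slc}, we may assume that $X\to T$ is as in
Lemma~\ref{l-hensel}. If $L$ is big, contract the $L$-trivial curves. The
resulting pair is numerically lc. So its log canonical divisor is $\Q$-Cartier
by \cite[Theorem 4.13]{Tan18}, and it is ample. If $L$ is not big, then
$\dim T=1$ and $L$ is torsion on the generic fibre. A nef vertical divisor is a
multiple of the closed fibre, so $L\sim_\Q0$.
\end{proof}

\begin{lem}[cf.\ {\cite[Theorem 6.9]{Sho}}]\label{l-link}
Let $F\to T$ be a projective contraction from a normal surface to a local
scheme, possibly a point. Let $(F,\Theta)$ be dlt with $K_F+\Theta\equiv0$.
If $\lfloor\Theta\rfloor$ is disconnected, then it consists of two disjoint
sections of a $T$-morphism from $F$ onto a one-dimensional scheme.
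\end{lem}

\begin{proof}
Write $\lfloor\Theta\rfloor=A+A'$ with $A$ a connected component, and run a
$(K_F+\Theta-\epsilon A)$-MMP. Each contracted curve is positive on $A$, so it
misses $A'$ by the connectedness theorem. Thus $A$ and $A'$ remain non-zero and
disjoint. If $-A$ became nef, then $A$ would contain the closed fibre and meet
$A'$. Hence we reach a Mori fibre space on which $A$ is relatively ample. As
$A'$ misses $A$, the base is one-dimensional and every component of $A'$ is
horizontal. Since $\Theta$ has degree two on the generic fibre, $A'$ is a
section and $A$ has degree one. By symmetry, $A$ is irreducible too.
\end{proof}

\begin{lem}\label{l-psef}
Let $(F,\Gamma+\Theta)$ be a $\Q$-factorial projective lc surface over a field,
where $\Gamma$ is an ample prime divisor. If a closed point $x\notin\Gamma$ is
an lc centre, then $N=K_F+\Gamma+\Theta$ is pseudo-effective.
\end{lem}

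\begin{proof}
Let $C$ be a curve through $x$, with coefficient $\beta$ in $\Theta$. Raise this
coefficient to one. By inversion of adjunction, the different on $C^n$ has
coefficient at least one at a point over $x$ and at a point over
$C\cap\Gamma$. Hence $(N+(1-\beta)C)\cdot C\ge0$. So $N\cdot C<0$ forces both
$C^2>0$ and $\beta<1$.

It follows that an $N$-MMP is an isomorphism near $x$, preserves the
hypotheses, and cannot end with a fibration onto a curve. If it ends with $-N$
ample, the connectedness theorem gives a curve through $x$ with $\beta=1$.
This is also impossible.
\end{proof}

\subsection{Cone theorem}

A {\em geometric curve} is a non-constant morphism from an integral projective
curve over $\overline{k(t)}$ to the geometric fibre over a closed point $t$.
Cartier divisors have integer degree on it. Numerical classes form a
finite-dimensional space \cite[Section 4]{LM}.

\begin{prop}\label{p-cone}
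Let $(X,\Delta)$ be an lc threefold, projective over $T$, with
$\dim\pi(X)\ge1$. There are $b>0$ and a finite set $\Sigma\subset T$ with the
following properties.
\begin{enumerate}
\item Each $(K_X+\Delta)$-negative extremal ray of $\NE(X/T)$ is spanned by a
geometric curve $C$ with $-(K_X+\Delta)\cdot C\le b$. These rays are discrete
in the half-space $K_X+\Delta<0$.
\item If $t\notin\Sigma$ is closed, then $X\times_T\Spec\MO_{T,t}$ has no
non-trivial small projective contraction for which $-(K_X+\Delta)$ is ample.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\pi$ is surjective. Let $u\in T$. A two-dimensional
component of $X_u$ is either the generic fibre or a prime divisor $F$ over a
closed point. In the second case, add to $\Delta$ a non-negative multiple of a
local principal divisor from $T$ so that $F$ has coefficient one. In both
cases, $K_X+\Delta$ restricts on the normalisation to the canonical divisor
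plus an effective divisor. By \cite[Theorem 4.2]{Tan18b}, its pull-back to the
minimal resolution $V$ of a normalised geometric component has the form
$K_V+\Delta_V$ with $\Delta_V\ge0$.

Spread out these surfaces, the components of $\Delta_V$, and the other
components of the geometric fibre over a finite cover of a dense open subset
$U\subset\overline{\{u\}}$. We may assume that all these families are flat with
geometrically integral fibres, that they cover $\pi^{-1}(U)$, and that the
families of surfaces are smooth. By Noetherian induction, finitely many such
$U$ stratify $T$. Let $\Sigma$ consist of the closed points that are strata.

On a fibre $V$ of a family of surfaces, a $(K_V+\Delta_V)$-negative extremal
ray is spanned by a component of $\Delta_V$ or, by Mori's theorem, by a
$(-1)$-curve, a ruling or a line $C$ with $-(K_V+\Delta_V)\cdot C\le3$. Call
these curves, and the members of the families of curves, distinguished. Their
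$-(K_X+\Delta)$-degrees have a common upper bound $b$. Every curve over $t$ is
numerically the sum of a class in $\NE(X_t)_{K_X+\Delta\ge0}$ and a
non-negative combination of distinguished curves over $t$. For ample $A$, the
distinguished curves negative on $K_X+\Delta+A$ have bounded $A$-degree, so
they give finitely many classes. This proves (1).

A contraction as in (2) contracts a distinguished curve. Such a curve deforms
\'etale locally over the cover of $U$; for the rational curves above, this is
because $H^1$ of the normal bundle vanishes. The deformations are contracted as
well. If $t\notin\Sigma$, they sweep out a subset of dimension at least two.
This proves (2).
\end{proof}

Let $\Delta$ be a $\Q$-divisor and let $H$ be a $\Q$-Cartier $\Q$-divisor.
Since degrees have bounded denominators, (1) has two standard consequences.
If $H$ is nef and positive on all negative extremal rays, then
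$K_X+\Delta+sH$ is nef for $s\gg0$. In an MMP with scaling of $H$, each
positive threshold is rational and is attained on a negative extremal ray.

\begin{lem}\label{l-plcont}
In the setting of Proposition~\ref{p-cone}, let $(X,\Delta)$ be $\Q$-factorial
and dlt. Every pl ray $R$ has a projective contraction, and every
$\Q$-divisor that is trivial on $R$ descends to its target as a $\Q$-Cartier
divisor.
\end{lem}

\begin{proof}
After perturbing, $(X,\Delta)$ is plt with $\Q$-boundary,
$\lfloor\Delta\rfloor=S$ and $S\cdot R<0$. Let $L$ be a nef Cartier divisor
that vanishes exactly on $R$. For $m\gg0$, both $mL-S$ and $mL-(K_X+\Delta)$
are ample.

We show that $L$ is semi-ample, which is local on $T$. By
Remark~\ref{r-generic} and Corollary~\ref{c-abund2}, this holds on
localisations of dimension at most two, and on $S^n$. So we are in the local
case, and only the closed fibre $X_t$ remains. As
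$\mathbb E(L|_{X_t})\subset S$, Theorem~\ref{k-sa} and Remark~\ref{r-adj}(1)
apply. Finally, if $M\cdot R=0$, the same argument applies to $M+mL$ for
$m\gg0$, so $M$ descends.
\end{proof}

\section{Minimal model program for Noetherian surfaces}\label{s-surface}

In this section, $X$ is an integral normal scheme of dimension two, projective
over a Noetherian scheme $T$, and $0\le\Delta\le1$. We may assume that
$\pi_*\MO_X=\MO_T$. Then $T$ is normal of dimension at most two.

\begin{dfn}\label{d-degree}
Let $C$ be a curve over a closed point $t$, and set
$\widehat X=X\times_T\Spec\widehat\MO_{T,t}$. Along the closed fibre, $X$ and
$\widehat X$ have the same completed local rings. Hence $\widehat X$ is
Cohen--Macaulay, and it is regular at the generic point of $C$. It has a
dualising sheaf $\omega$, induced by a dualising complex of
$\widehat\MO_{T,t}$.

Let $Y$ be the normalisation of the unique irreducible component of
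$\widehat X$ containing $C$. This is an excellent normal surface with a unique
curve $C_Y$ over $C$. A divisor $D$ on $X$ is Cartier outside a finite set, so
it has a pull-back $D_Y$. Let $K^Y$ be a divisor of the reflexive hull of
$\omega|_Y$. Using Mumford's intersection numbers over $k(t)$, we set
$$D\cdot C=D_Y\cdot C_Y,\qquad K_X\cdot C=K^Y\cdot C_Y.$$
\end{dfn}

These are the usual numbers if $D$ is Cartier, or if $X$ is as in \cite{Tan18}.
We have $D\cdot C\ge0$ for every prime divisor $D\ne C$. By the trace map, we
may take $K^Y-K_Y$ effective and not containing $C_Y$.

\begin{lem}\label{l-choice}
If $K_X+\Delta$ is not nef, then either there is a curve $C$ with $C^2<0$ and
$(K_X+\Delta)\cdot C<0$, or $X$ has a contraction as in
Theorem~\ref{main}{\em (2)(b)}.
\end{lem}

\begin{proof}
If $\dim T=2$, there are finitely many curves over closed points, and all have
negative self-intersection.

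If $\dim T=1$, the generic fibre is regular and geometrically irreducible.
So $\widehat X$ is integral, and $(K_X+\Delta)\cdot\pi^*t$ equals the degree
on the generic fibre for every closed $t$. Only finitely many fibres are
reducible, and their components are exactly the curves with $C^2<0$. Suppose
that none of these is $(K_X+\Delta)$-negative. Then some irreducible fibre is
negative. Hence all fibres are negative, and so all are irreducible. We take
$Z=T$.

If $\dim T=0$, let $\mu:V\to X$ be the minimal resolution. Write
$\mu^*(K_X+\Delta)=K_V+\Delta_V$ and $\mu^*\mu_*A=A+N$ with $A$ ample. Both
$\Delta_V$ and $N$ are effective. Apply \cite[Theorem 2.14]{Tan18} to
$\Delta_V+\epsilon N$ and $\epsilon A$, and push forward. This gives a
$(K_X+\Delta)$-negative curve $C$ that is extremal in the closed cone of
effective Weil divisor classes. If $C^2>0$, then $C$ lies in the interior of
this cone, so the cone is a ray and we take $Z=T$. If $C^2=0$, then $\mu^*C$
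is nef and $K_V\cdot\mu^*C<0$. By Riemann--Roch it defines a fibration
$X\to Z$, whose fibres are irreducible by extremality.
\end{proof}

\begin{lem}\label{l-vanish}
Let $C$ be a curve with $C^2<0$ and $(K_X+\Delta)\cdot C<0$. Then $C$ contains
no inert point, and $H^1(\MO_{mC})=0$ for all $m>0$.
\end{lem}

\begin{proof}
Let $\mu:V\to Y$ be the minimal resolution and $C'$ the strict transform of
$C_Y$. Write $\mu^*K_Y=K_V+\Xi$, so that $\Xi\ge0$. The number
$h=h^0(\MO_{C'})$ divides the degree of every Cartier divisor on $C'$. Thus
$K_V\cdot C'\ge-2h-C'^2\ge-h$. If $C$ contains an inert point, then
$\Xi\cdot C'\ge h$ and $C\not\subset\Supp\Delta$. This gives
$(K_X+\Delta)\cdot C\ge0$, a contradiction.

Since $\Delta\le1$, we have $(K_X+jC)\cdot C<0$ for $j\ge1$. Put
$\omega(jC)=\mathcal Hom(\MO_{\widehat X}(-jC),\omega)$. By duality,
$H^1(\MO_{mC})$ is dual to $H^0(\omega(mC)/\omega)$. It therefore suffices to
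show that $G_j=\omega(jC)/\omega((j-1)C)$ has no sections. This is a
torsion-free sheaf of rank one on $C$. Pull-back gives a map from $G_j$ to the
direct image of $\MO_{C'}(\lfloor\mu^*(K^Y+jC_Y)\rfloor)$, which is generically
an isomorphism. That invertible sheaf has degree at most
$(K_X+jC)\cdot C<0$.
\end{proof}

\begin{thm}\label{t-surface}
Theorem~\ref{main} holds in case {\em (D2)}.
\end{thm}

\begin{proof}
Let $C$ be as in Lemma~\ref{l-vanish}. Then $X$ is $\Q$-factorial along $C$, so
some multiple $G$ of $C$ is Cartier. By \cite[Proposition 11.1]{Lip}, an
invertible sheaf of non-negative degree on $mC$ is globally generated and has
no $H^1$. It is trivial if its degree is zero.

Choose a $\pi$-very ample $A$ such that $R^1\pi_*\MO_X(A)=0$ and
$(A+lG)\cdot C=0$ for some integer $l>0$. Restricting to $G$ shows inductively
that $R^1\pi_*\MO_X(A+jG)=0$ for $0\le j\le l$. Hence $A+lG$ is $\pi$-free.
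It defines a contraction $f:X\to X_1$ of $C$ onto a normal projective
$T$-scheme.

By the theorem on formal functions, an invertible sheaf near $C$ of degree zero
on $C$ descends along $f$. So the Picard number drops by one. For a divisor
$D$ on $X_1$, apply this to a multiple of the divisor $f^{-1}_*D+qC$ of degree
zero on $C$. It follows that $f(C)$ is a $\Q$-factorial point. The other points
are unchanged, so (D2) is preserved. The process stops, and
Lemma~\ref{l-choice} describes its end.
\end{proof}

\begin{rem}\label{r-contains}
Let $(X,\Delta)$ be an lc surface as in \cite{Tan18}, and let $x$ be a point
that is not $\Q$-factorial. Then $x$ is inert. Indeed, $x\notin\Supp\Delta$ by
\cite[Theorem 4.13]{Tan18}, and $x$ is not rational by \cite{Lip}. On the
minimal resolution of $x$, put $G=\lfloor\Xi\rfloor$. We have
$R^1\mu_*\MO(-G)=0$ by \cite[Proposition 3.2]{Tan18}. So $G$ is connected and
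$H^0(\omega_G)\ne0$. As $\omega_G\equiv-\{\Xi\}|_G$, the divisor $\{\Xi\}$
misses $G$. Since $\Xi$ has full support, $G$ is the whole exceptional locus.
Log canonicity is preserved by our steps, again by \cite[Theorem 4.13]{Tan18}.

Similarly, a Gorenstein point outside $\Supp\Delta$ on an excellent surface is
rational or inert, because its discrepancies are integers.
\end{rem}

\begin{thm}\label{t-spaces}
Drop the condition on closed points in {\em (D2)}. Then finitely many
contractions of $(K_X+\Delta)$-negative curves, through normal algebraic spaces
proper over $T$, lead to {\em (a)} or {\em (b)} of Theorem~\ref{main}.
\end{thm}

\begin{proof}
If $\dim T\ge1$, contract $C$ over the henselisation at $t$ by
Lemma~\ref{l-hensel}. Spread the contraction to an elementary \'etale
neighbourhood of $t$, and glue it to $X\setminus X_t$. The result is projective
\'etale locally on $T$. If $\dim T=0$, apply \cite[Corollary 6.12]{Art} on a
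resolution, following Sakai \cite{Sak}. In both cases
Definition~\ref{d-degree} and the proof of Lemma~\ref{l-choice} apply to the
new space. The number of curves with $C^2<0$ drops if $\dim T\ge1$, and the
rank of the Weil numerical class group drops if $\dim T=0$.
\end{proof}

\section{Pl-flips}\label{s-flip}

\begin{dfn}
A {\em pl germ} consists of a small projective birational morphism $X\to Z$
of threefolds, not an isomorphism, and a plt pair $(X,S+B)$ with $\Q$-boundary.
We require that $Z$ be local, with closed point $z$, that $-S$ and
$-(K_X+S+B)$ be ample, and that every Weil divisor on $X$ be $\Q$-linearly
equivalent to a multiple of the prime divisor $S$. The germ is {\em bad} if it
has no flip, that is, if $\bigoplus_{m\ge0}\MO_Z(mS)$ is not finitely
generated.
\end{dfn}

By Lemma~\ref{l-plcont}, a small pl contraction becomes a pl germ after we
localise its target and perturb the boundary. This section proves the
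following theorem.

\begin{thm}\label{t-pl}
No pl germ is bad. Hence all pl steps exist.
\end{thm}

\subsection{Two criteria}

Let $V$ be the normalisation of the image of $S$ in $Z$. It is local by
Remark~\ref{r-adj}(1).

\begin{dfn}
A {\em marking} of a pl germ consists of the following data.
\begin{enumerate}
\item A $\Q$-divisor $D\ge0$ and $\tau\in\Q_{>0}$ such that, for
$\Delta=B+\tau D$, the pair $(X,S+\Delta)$ is plt and $K_X+S+\Delta\sim_\Q0$.
We write $B_V+tD_V$ for the push-forward of $\Diff_{S^n}(B+tD)$ to $V$, and
$\Delta_V$ for its value at $t=\tau$.
\item A projective birational morphism $V_\Gamma\to V$ with a single
exceptional curve $\Gamma$ such that $(V_\Gamma,\Gamma+\Delta_V)$ is plt.
We write $B_\Gamma+tD_\Gamma$ and $\Delta_\Gamma$ for the resulting differents
on $\Gamma$.
\end{enumerate}
\end{dfn}

The data (1) exist after a base change as in Remark~\ref{r-generic}. For (2),
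take a non-trivial log resolution of the klt pair $(V,\Delta_V)$, give its
exceptional curves coefficient one, and stop the MMP over $V$ before the last
step. We have $\deg(K_\Gamma+\Delta_\Gamma)<0$. Also $D_\Gamma\ne0$, because
$D$ is ample. Consider the following property.
\begin{enumerate}
\item[(W)] If $G\ge0$ and $\deg(K_\Gamma+\Delta_\Gamma+G)\le0$, then
$(\Gamma,\Delta_\Gamma+G)$ is lc. It is klt unless the degree is zero and $G$
is supported at one point.
\end{enumerate}

\begin{lem}\label{l-criteria}
A pl germ has a flip in each of the following cases.
\begin{enumerate}
\item There is $\Theta\ge B$ with $-(K_X+S+\Theta)$ nef such that
$(S^n,\Diff\Theta)$ is plt along a curve $A$ which has coefficient one and is
not exceptional over $V$.
\item The germ has a marking for which {\em (W)} fails.
\end{enumerate}
\end{lem}

\begin{proof}
The hypotheses persist under Remark~\ref{r-generic} and under completion, so
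it suffices to check the condition in Theorem~\ref{k-plus}(3). We may assume
that $G$ there is a principal divisor from $V$.

(1) By connectedness, the pair is plt and $A$ is the spectrum of a discrete
valuation ring. Write $G=mA+G'$ with $A\not\subset G'$. The divisor
$-(K_{S^n}+\Diff\Theta+\epsilon G')$ is nef, hence semi-ample by
\cite[Theorem 4.2]{Tan18}. For small $\epsilon$, the different on $A$ has
coefficient less than one, so that pair is globally $+$-regular. Now apply
Theorem~\ref{k-plus}(2), noting that $A$ has coefficient less than one in
$\Diff B$.

(2) There is a point $P$ such that $K_\Gamma+\Delta_\Gamma$ still has negative
degree after the coefficient of $P$ is raised to one. This remains true for
$\Delta_V+\epsilon G$ in place of $\Delta_V$. Apply Theorem~\ref{k-plus}(2)
first to $P\subset\Gamma$ and then to $\Gamma\subset V_\Gamma$. It follows that
$(V,\Delta_V+\epsilon G)$ is globally $+$-regular. So is its crepant pull-back
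to $S^n$, whose boundary is at least $\Diff B+\epsilon G$.
\end{proof}

The next lemma is known \cite{HWa,TY}. We give the proof in our setting.

\begin{lem}\label{l-dlt}
Let $X$ be a $\Q$-factorial threefold and $\Theta\ge0$ a $\Q$-divisor.
\begin{enumerate}
\item Let $Y\to X$ be projective and birational, with $Y$ $\Q$-factorial. Every
extremal ray over $X$ is negative on some exceptional divisor. If it has a
small projective contraction, it is positive on another one.
\item If $(X,\Theta)$ is lc, it has a crepant $\Q$-factorial dlt model
containing any prescribed lc place.
\item Let $S$ have coefficient one in $\Theta$ and let $x\in S$. If the adjoint
pair on $S^n$ is lc (resp.\ klt) over $x$, then $(X,\Theta)$ is lc
(resp.\ plt) at $x$.
\end{enumerate}
\end{lem}

\begin{proof}
Every normal projective birational model of $X$ carries an effective
exceptional anti-ample divisor supported on its whole exceptional locus.
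Apply this to $Y$ and to the target of the small contraction. This gives (1).

Take a log resolution. Give the exceptional divisors coefficient one, truncate
the other coefficients at one, and run an MMP over $X$. By (1), every step is
pl, and each flipping ray is positive on a second component of the reduced
boundary. After slightly lowering the remaining coefficients,
Lemma~\ref{l-criteria}(1) gives the flip. We reach $g:Y\to X$ with
$K_Y+\Theta_Y+N=g^*(K_X+\Theta)$, where $(Y,\Theta_Y)$ is dlt and $-N$ is nef.
By the negativity lemma $N\ge0$, and $\Supp N\subset\lfloor\Theta_Y\rfloor$.
In the lc case $N=0$ and no lc place is contracted. This proves (2).

If $(X,\Theta)$ is not lc at $x$, then $N$ contains $g^{-1}(x)$. So $N$ meets
$S$ over $x$, and the adjoint pair is not lc. If $(X,\Theta)$ is lc but not plt
at $x$, then either $g^{-1}(x)$ lies in the exceptional divisor or $(X,\Theta)$
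is dlt at $x$. In both cases another component of $\lfloor\Theta_Y\rfloor$
meets $S$ over $x$, so the adjoint pair is not klt.
\end{proof}

\subsection{The two-ray game}

In this subsection and the next, we fix a bad marked germ. It satisfies (W).

A $\Q$-divisor $\Phi\ge0$ on $Z$ is {\em tame} if $\Phi\sim_\Q0$,
$S\not\subset\Supp\Phi$, and $(V,\Delta_V+\Phi|_V)$ is lc with $\Gamma$ as its
only lc place. Then $\Theta=S+\Delta+\Phi$ is an lc boundary on $X$, by
Lemma~\ref{l-dlt}(3) and because $S$ contains the closed fibre. We also write
$\Theta$ for its crepant transforms.

Tame divisors exist. Choose $G\ge0$ on $\Gamma$ with at least two points in its
support and with $K_\Gamma+\Delta_\Gamma+G\sim_\Q0$. By Serre vanishing on
$V_\Gamma$, a multiple of $G$ is cut out by the strict transform of a principal
divisor on $V$. The image of $S$ in $Z$ is normal outside $z$, so a power of
the defining function descends to it and lifts to $Z$. A suitable multiple of
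the resulting divisor is tame by (W).

\begin{lem}\label{l-chain}
Let $\Phi$ be tame and let $F$ be an lc place of $(X,\Theta)$. On any normal
projective model over $Z$ on which $F$ is a divisor and $\Theta\ge0$, the
closed fibre of $F^n$ is connected, and the adjoint pair on $F^n$ is plt along
every curve of coefficient one.
\end{lem}

\begin{proof}
Take a dlt model $Y$ containing $F$, and pass to the henselisation of $Z$. The
divisor $\lfloor\Theta\rfloor$ contains the closed fibre, so it is connected.
The reduced boundary of $S^n$ is at most the proper curve $\Gamma$.

Suppose that a component of $\lfloor\Theta\rfloor$ has a proper boundary curve
that meets no third component. By Lemma~\ref{l-link}, there are two
possibilities. Either this is its only boundary curve, or it has exactly one
more, disjoint from the first, and the component is proper over $z$.
Starting from $S$, we see that the components form a chain without triple
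points. Only $S$ and the last one can fail to be proper over $z$.

Hence no component splits under henselisation, which gives the first
assertion. Moreover, the adjoint pair on $F^n$ has finitely many lc places.
A non-plt point on a curve of coefficient one would give infinitely many.
\end{proof}

Together with Lemma~\ref{l-criteria}(1), this gives the following fact.
\begin{enumerate}
\item[$(*)$] On such a model, consider a small pl ray for a boundary at most
$\Theta$. If some component of $\lfloor\Theta\rfloor$ is positive on the ray,
then the flip exists.
\end{enumerate}

For a prime divisor $E$ over $X$, put
$$\sigma(E)=\ord_E(S),\qquad\alpha(E)=a(E;X,S+\Delta),$$
where $\sigma(E)$ is computed on $X$.

\begin{prop}\label{p-game}
Let $\Phi$ be tame and let $E$ be an exceptional lc place of $(X,\Theta)$.
\begin{enumerate}
\item There is a projective birational morphism $g:W\to X$ with exceptional
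locus $E$ and with $W$ $\Q$-factorial. On $W$ we have $S\cap E=\Gamma$ and
$g(E)=g(\Gamma)$.
\item There is a sequence of flips $W\dashrightarrow W'$, isomorphic at the
generic point of $\Gamma$, after which $-E$ is ample. On $W'$ we have
$S\cap E=\Gamma$, $S^n=V_\Gamma$ and $S\cdot\Gamma>0$. The divisor $E$ is
proper over $z$. The pair $(E^n,\Gamma+\Delta_E)$ obtained by adjunction from
$K_{W'}+S+E+\Delta$ is plt.
\item The divisor $S$ is nef on $W'$ and defines a small contraction
$W'\to Z'$. It is pl for the plt pair $(W',E+(1-\epsilon)S+\Delta)$, and it has
no flip.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\sigma=\sigma(E)$ and $\alpha=\alpha(E)>0$.

\step{1} We extract $E$. Take a dlt model $Y$ containing $E$. For small
$\epsilon>0$, the plt boundary $\Theta_\epsilon=S+\Delta+(1-\epsilon)\Phi$ has
effective crepant transform on $Y$. Raise the coefficients of the exceptional
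divisors other than $E$ to one, and run an MMP over $X$. All steps are pl, and
they exist by Lemma~\ref{l-dlt}(1) and $(*)$. Exactly the raised divisors are
contracted. This gives $W$.

The non-empty intersection $S\cap E$ consists of lc places over $V$, so it is
$\Gamma$. In particular $E\cdot\Gamma<0$. On $W$ and its small modifications,
all divisor classes are rational combinations of $S$ and $E$, and
\begin{equation}\label{e-alpha}
K+S+E+\Delta\sim_\Q\alpha E.
\end{equation}

\step{2} We make $-E$ ample. The cone $\NE(W/Z)$ has two rays $R_0$ and $R_1$.
For $t=\sigma\ge0$, we have
$$E\cdot R_0<0,\qquad(S+tE)\cdot R_0=0,\qquad(S+tE)\cdot R_1<0.$$
Suppose that $E\cdot R_1>0$. Then $S\cdot R_1<0$, so $R_1$ is pl for
$\Theta_\epsilon-\epsilon'E$ with $0<\epsilon'\ll1$. It is small and does not
contain $\Gamma$, and we flip it by $(*)$. The displayed conditions hold again
for a larger $t$, with $R_0$ the flipped ray.

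After finitely many flips we reach $W'$, on which $-E$ is nef. Then $E$
contains the closed fibre. So $\Gamma$ is the only curve of $S$ over $z$, and
$S^n=V_\Gamma$. If $E\cdot R_1=0$, then $S\cdot R_1<0$, so $\Gamma$ spans $R_1$.
This contradicts $E\cdot\Gamma<0$. Thus $-E$ is ample.

By Lemma~\ref{l-chain}, (\ref{e-alpha}) and the connectedness theorem,
$(E^n,\Gamma+\Delta_E)$ is plt. Hence $(W',E+(1-\epsilon)S+\Delta)$ is plt by
Lemma~\ref{l-dlt}(3). For small $\epsilon$, both rays are pl for this pair. So
every nef $\Q$-divisor on $W'$ is semi-ample.

\step{3} We show that $S\cdot\Gamma>0$ on $W'$. Otherwise there is $\mu\ge0$
such that $L=S-\mu E$ is nef and $L\cdot\Gamma=0$. Some member of $|mL|$ misses
$\Gamma$, and hence misses $S$. Its image on $Z$ spans with $mS$ a pencil that
has no base points outside $z$. The normalised graph of this pencil is small
over $Z$, and $S$ is ample on it. So the germ has a flip, a contradiction.

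Thus $\Gamma^2>0$ on $E^n$, and $E$ is proper over $z$. No curve flipped in
Step 2 lies in $E$, so $E^n_{W'}\to E^n_W$ is a morphism. Therefore
$\Gamma^2>0$ on $E^n_W$ as well, which gives $g(E)=g(\Gamma)$.

\step{4} Now $S$ is nef on $W'$. Increase $t$ from zero as long as $S+tE$ is
nef. At the threshold, it vanishes on a ray $R$ with $E\cdot R<0$ and
$S\cdot R\ge0$. This ray is pl for $E+(1-\epsilon)S+\Delta$. If it is
divisorial, its contraction is small over $Z$ with $S$ ample, so the germ has a
flip. If it is small and its flip exists, we flip and increase $t$ again.

By $(*)$, the flip exists whenever $t>0$, and the process is finite. As the
germ is bad, the first threshold is $t=0$, and its ray is small and has no
flip.
\end{proof}

\subsection{The choice of the divisor}\label{ss-last}

Call $E\ne S$ {\em admissible} if it is an lc place for some tame $\Phi$.
Call it {\em extendable} if $\Phi$ can be chosen so that the adjoint pair on
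$E^n$ has an lc place other than $\Gamma$.

\begin{lem}\label{l-extend}
Let $E\subset W'$ be as in Proposition~\ref{p-game}. Suppose that
$\Phi_E\ge0$ is a $\Q$-divisor with
$K_{E^n}+\Gamma+\Delta_E+\Phi_E\equiv0$. If this pair is lc and is plt along
$\Gamma$, but is not plt, then $E$ is extendable.
\end{lem}

\begin{proof}
By Theorem~\ref{k-slc} and (\ref{e-alpha}), we have
$\Phi_E\sim_\Q-\alpha(E)E|_{E^n}$. A power of a defining section descends to
$E$, since $E^n\to E$ is a universal homeomorphism in characteristic $p$. A
further power lifts to $W'$ by Serre vanishing. This gives $\Phi$ on $Z$ with
$\ord_E\Phi=\alpha(E)$, whose strict transform restricts to $\Phi_E$. The
resulting different on $\Gamma$ is klt. So $\Phi$ is tame, by inversion of
adjunction on $V_\Gamma$.
\end{proof}

Put $\alpha_0=a(\Gamma;V,\Delta_V)$. If $k$ is the index along $\Gamma$ from
Remark~\ref{r-adj}(2), then restricting (\ref{e-alpha}) to $S$ gives
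$\alpha(E)=k\alpha_0$.

\begin{lem}\label{l-bounded}
There is $q\in\Z_{>0}$ such that every exceptional admissible $E$ is an lc
place for a tame $\Phi$ with $q(K_X+\Theta)\sim0$.
\end{lem}

\begin{proof}
Applying Theorem~\ref{k-plus}(1) to a point of $\Gamma$ shows that
$\BB(\Gamma,L)\ne0$ for Cartier $L$ of large degree. After multiplying by a
section, we can therefore fix $\mu>\alpha_0$ and
$$0\ne\xi\in\BB(\Gamma,-\mu\Gamma|_\Gamma)$$
such that $\mu\Gamma$ is Cartier on $V_\Gamma$ and $\xi$ has at least two
distinct zeros. These choices do not depend on $E$.

Complete $Z$ and apply Theorem~\ref{k-plus}(1) twice. First $\xi$ lifts to
$\BB(V_\Gamma,-(\mu-\epsilon)\Gamma)$ for $0<\epsilon\ll1$. As
$-(\mu-\epsilon)\Gamma$ is the restriction of the ample divisor
$-k(\mu-\epsilon)E$, it then lifts to
$$H^0(W',K_{W'}+S+E-k\mu E).$$
The double residue map on this module has a target of finite length. So a lift
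exists before completion too.

Let $G\ge0$ be the divisor of this lift. It does not contain $\Gamma$, and
$$(G+\Delta)|_\Gamma=\ddiv\xi+\Delta_\Gamma,\qquad
G+\Delta\sim_\Q-k(\mu-\alpha_0)E.$$
Let $\Phi$ be the image of $\frac{\alpha_0}{\mu-\alpha_0}(G+\Delta)$ on $Z$.
Then $\ord_E\Phi=\alpha(E)$, and $\Phi$ is tame by (W). On $Z$ we have
$G\sim K_Z+S$. Hence the index of $K_Z+\Theta$ is bounded independently of $E$.
\end{proof}

\begin{prop}\label{p-last}
Some exceptional admissible divisor is not extendable.
\end{prop}

\begin{proof}
Put $\theta(E)=\sigma(E)/\alpha(E)$.

\step{1} There is $\theta_0>0$ such that $\theta(E)>\theta_0$ for all
admissible $E$, and all admissible divisors are exceptional.

Fix $H\in|-mS|$ on $X$ not containing the image of $\Gamma$, and let $E$ be
exceptional. Then $\ord_EH=0$. So on $W'$ we have $H\sim_\Q-m(S+\sigma(E)E)$ and
$\Gamma\not\subset H$. The number $H\cdot\Gamma>0$ can be computed on
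$V_\Gamma$, so it does not depend on $E$. By (\ref{e-alpha}),
$$0<S\cdot\Gamma=-\theta(E)\deg(K_\Gamma+\Delta_\Gamma)-\tfrac1mH\cdot\Gamma.$$
This gives $\theta_0$.

On a dlt model for $\Phi$, every lc place is a component of
$\lfloor\Theta\rfloor$ or is monomial along the intersection of two
components. Both $\sigma$ and $\alpha=\ord\Phi$ are linear in the weights.
A non-exceptional component other than $S$ would have $\sigma=0$. It would thus
give exceptional lc places with $\theta$ arbitrarily small, so there is none.
Linearity also shows that, for fixed $\Phi$, the function $\theta$ attains its
minimum on the lc places other than $S$. Such places exist, as the pair is not
plt.

\step{2} Let $E$ be an lc place for $\Phi$, and suppose that the adjoint pair
on $E^n$ has an lc place $\Gamma'\ne\Gamma$. We claim that $\theta(E)$ is not
minimal for $\Phi$, and that
\begin{equation}\label{e-bound}
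a(\Gamma';E^n_W,\Gamma+\Delta_E)\le\alpha_0/\sigma(E).
\end{equation}
In this step we work on $W$.

Since $-E$ is $g$-ample and $g(\Gamma)=g(E)$, the connectedness theorem shows
that $(E^n,\Gamma+\Delta_E)$ is plt. So $(W,E+\Delta)$ is plt along
$E\setminus S$. By Lemma~\ref{l-chain}, the centre of $\Gamma'$ misses $\Gamma$.
Hence $(W,\Theta)$ has an lc place $E'\ne E$ whose centre meets
$E\setminus S$. With $\lambda=\ord_{E'}(E)$, we get
$$\sigma(E')=\lambda\sigma(E),\qquad
\alpha(E')=\lambda\alpha(E)+a(E';W,S+E+\Delta)>\lambda\alpha(E).$$
Thus $\theta(E')<\theta(E)$.

Let $\Phi_E$ be the restriction to $E^n$ of the strict transform of $\Phi$.
Take a dlt model of $(E^n,\Gamma+\Delta_E+\Phi_E)$ that contains $\Gamma'$ and
is an isomorphism near $\Gamma$. Apply Lemma~\ref{l-link} over the Stein
factorisation of $E^n\to g(E)$, localised at a closed point below $\Gamma'$.
We obtain a nef fibre class $\ell$, contracted in $X$, with
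$\Gamma\cdot\ell=\Gamma'\cdot\ell=1$. The left side of (\ref{e-bound}) is the
coefficient of $\Gamma'$ in the pull-back of $\Phi_E$. So it is at most
$$\Phi_E\cdot\ell=-\alpha(E)E\cdot\ell
=\frac{\alpha(E)}{\sigma(E)}S\cdot\ell
=\frac{\alpha(E)}{k\sigma(E)}=\frac{\alpha_0}{\sigma(E)}.$$

\step{3} Suppose that every admissible divisor is extendable. Let $\mathcal M$
be the set of those $E$ that minimise $\theta$ for some tame $\Phi$ with
$q(K_X+\Theta)\sim0$. It is non-empty by Lemma~\ref{l-bounded} and Step 1.

For such $E$ and $\Phi$, Step 2 shows that $\Gamma$ is the only lc place on
$E^n$. All other divisors over $E^n$ therefore have log discrepancy at least
$1/q$. Apply this to the divisor $\Gamma'$ given by extendability. Then
(\ref{e-bound}) yields $\sigma(E)\le q\alpha_0$, and Step 1 bounds $\alpha(E)$.
The denominators of $\sigma$ and $\alpha$ are bounded. So $\theta(\mathcal M)$
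is finite.

Choose $E\in\mathcal M$ with $\theta(E)$ least. By Step 2, some admissible $E'$
has $\theta(E')<\theta(E)$. By Lemma~\ref{l-bounded}, some $E''\in\mathcal M$
has $\theta(E'')\le\theta(E')$. This is a contradiction.
\end{proof}

\subsection{The induction}\label{ss-induction}

Fix $r\in\Z_{>0}$, and consider all bad marked germs with $rB$ and $rD$
integral. For each of them, define $c>\tau$ by
$$\deg(K_\Gamma+B_\Gamma+cD_\Gamma)=0.$$
The pair $(\Gamma,B_\Gamma+cD_\Gamma)$ is lc by (W). Call the germ
{\em special} if this pair is not klt. Then $D_\Gamma$ is supported at one
point $P$, which has coefficient one.

For a special germ, we rescale degrees so that $\deg P=1$, and set
$d=\deg D_\Gamma$. Choose a rational function $u$ with $\ord_Su=1$. Push
$(S-\ddiv u)|_{S^n}$ forward to $V$, and let $\mathcal S$ be its strict
transform on $V_\Gamma$. For $(i,j)\in\Z^2$, the restriction of
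$i\mathcal S+j\Gamma$ to $\Gamma$ is a $\Q$-divisor, well defined up to
principal divisors. The degree of its part away from $P$ defines a homomorphism
$$\psi:\Z^2\to\Q/\Z.$$
Let $\nu$ be the order of its image. It does not depend on $u$.

\begin{lem}\label{l-acc}
The numbers $c$ satisfy the ACC. For fixed $c$, so do the numbers $\nu d$.
\end{lem}

\begin{proof}
Apply the formula for the different \cite[Corollary 3.45]{Kol13} twice. Each
coefficient of $B_\Gamma+tD_\Gamma$ has the form
$$1-\frac{1-\sum_jn_jb_j}{m},\qquad b_j=1-\frac{1-(u_j+v_jt)/r}{m_j},$$
with $m,m_j,n_j\in\Z_{>0}$ and $u_j,v_j\in\Z_{\ge0}$. Here $m$ annihilates the
local class group of $V_\Gamma$, and $m_j$ annihilates that of $X$ along the
$j$-th boundary curve.

Suppose that $c$ increases strictly along a sequence of germs, and put $t=c$.
The non-zero coefficients and the non-zero $b_j$ are bounded below and are at
most one. The total degree over $H^0(\MO_\Gamma)$ is two. After passing to a
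subsequence, the number of terms and the degrees of the points are constant,
and all the integers above are non-decreasing. Then each coefficient is
non-decreasing, hence constant. But a coefficient at a point of $D_\Gamma$
increases strictly. This is a contradiction.

For $t=0$, the same formula shows that the coefficients of $B_\Gamma$ satisfy
the descending chain condition. For a special germ, $1-cd$ is the coefficient
of $P$ in $B_\Gamma$, so $d$ satisfies the ACC. The other coefficients are less
than one, and their total degree over $H^0(\MO_\Gamma)$ is zero or one. Hence
they lie in a finite set. This bounds $m$ and the $m_j$ away from $P$. As $P$
has degree at most two over $H^0(\MO_\Gamma)$, it also bounds $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-pl}]
Suppose that bad marked germs exist for some $r$. Choose one with $c$ maximal.
If possible, choose it non-special. Otherwise choose it with $\nu d$ maximal.
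Take $E$ as in Proposition~\ref{p-last}, and let $W'\to Z'$ be the contraction
of Proposition~\ref{p-game}(3), with ray $R$. Its exceptional curves miss $S$.
Choose a closed point $z'\in Z'$ over which the flip does not exist.

\step{1} We construct a bad marked germ over $z'$ with $c'\ge c$.

On $W'$ we have $D\sim_\Q-e_1S-e_2E$ with $e_1>0$ and
$e_2\ge e_1\sigma(E)>0$. Hence $D\cdot R>0$, and $(W',E+B)$ defines a bad pl
germ over $z'$. Put $N_t=K_{W'}+S+E+B+tD$. By Remark~\ref{r-adj}(2),
$\Gamma\not\subset\Supp\Delta$, and $N_t$ restricts to
$K_\Gamma+B_\Gamma+tD_\Gamma$ through either $S$ or $E$.

Write $N_c\sim_\Q y_1S+y_2E$. By (\ref{e-alpha}) we have $y_1<0$, and then
$N_c\cdot\Gamma=0$ gives $y_2<0$. Thus
\begin{equation}\label{e-sign}
N_\tau\cdot R<0<N_c\cdot R.
\end{equation}
Let $\tau'\in(\tau,c)$ satisfy $N_{\tau'}\cdot R=0$.

Let $F$ be the normalisation of the image of $E$ in $Z'$, and let $x\in F$ be
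the point over $z'$. The morphism $E^n\to F$ is a
$(K_{E^n}+\Gamma+\Delta_E)$-MMP. So $F$ is $\Q$-factorial. The curve $\Gamma$
is ample on $F$ and misses $x$. Write $K_F+\Gamma+B_F+tD_F$ for the
push-forward of $N_t|_{E^n}$. This pair is plt for $t=\tau$.

We claim that it is plt for all $t\in[\tau,c)$. Otherwise, take the first $t$
for which it is not plt. The pair is then lc, and it is plt along $\Gamma$ by
(W). Every curve meets $\Gamma$, so some point outside $\Gamma$ is an lc
centre. Lemma~\ref{l-psef} now contradicts $N_t\cdot\Gamma<0$.

For $t=\tau'$, the morphism $E^n\to F$ is crepant. By Lemma~\ref{l-dlt}(3),
$(W',E+B+\tau'D)$ is plt over $z'$. Complete $D$ and $\tau'$ to a marking by
choosing a curve $\Gamma'$ over $x$. Its log discrepancy is positive for all
$t<c$, so $c'\ge c$.

By maximality, $c'=c$. Thus $\Gamma'$ is an lc place of the lc pair
$(F,\Gamma+B_F+cD_F)$. By Lemma~\ref{l-psef}, the log canonical divisor of this
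pair is pseudo-effective. It has degree zero on the ample curve $\Gamma$, so
\begin{equation}\label{e-cy}
K_F+\Gamma+B_F+cD_F\equiv0.
\end{equation}

\step{2} Both germs are special.

By (\ref{e-sign}) and the negativity lemma, the crepant pull-back of
(\ref{e-cy}) to $E^n$ has boundary at least $\Gamma+\Delta_E$. The inequality
is strict along every curve contracted to a point of $F$. If the original germ
were not special, this pair would be plt along $\Gamma$.
Lemma~\ref{l-extend} would then make $E$ extendable. So the original germ is
special.

On a dlt model of (\ref{e-cy}), the curve $\Gamma$ meets another component of
the reduced boundary. By Lemma~\ref{l-link}, the non-klt locus on $F$ is
connected. Hence a curve $C$ of coefficient one passes through $x$. It meets
$\Gamma$, necessarily at $P$, and no third boundary component passes through
$P$. It follows that $\Supp D_F=C$ and that the non-klt locus is
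$\Gamma\cup C$.

Let $\widetilde F\to F$ extract $\Gamma'$, and let $\widetilde C$ and
$\widetilde D$ be the strict transforms of $C$ and $D_F$. As $\widetilde C$
meets $\Gamma'$, the new germ is special. Denote its data by $P'$, $d'$,
$\psi'$ and $\nu'$.

\step{3} We prove that
\begin{equation}\label{e-nu}
\frac{\nu'd'}{\nu d}=1-\frac{\widetilde D^2}{D_F^2}.
\end{equation}

Resolve $P$ and $P'$ minimally. By Remark~\ref{r-adj}(2), we obtain a chain
$\Gamma=C_0,C_1,\dots,C_n,C_{n+1}=\Gamma'$ of curves with coefficient one, which
contains $\widetilde C$. For $1\le l\le n$, the two neighbours of $C_l$ account
for its whole different, by (\ref{e-cy}). So $C_l$ is regular, lies in the
regular locus, and meets no other boundary component. Also, both of its nodes
are rational over $H^0(\MO_{C_l})$. Hence all nodes have degree one in our
normalisation, and every curve has integer intersection number with $C_l$.

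Choose a rational function $u'$ with $\ord_Eu'=1$. Push
$(E-\ddiv u')|_{E^n}$ forward to $F$ and delete its $\Gamma$-component. Call the
result $\mathcal E$. Its coefficients outside the boundary are integers, since
$W'$ is regular at the generic point of a curve where the different vanishes.
Near $x$, it is the divisor $\mathcal S$ of the new germ.

We may also compute $\nu$ from $\mathcal E$. Indeed, consider the integral
combinations of $S$ and $E$ on $W'$ that are Cartier at the generic point of
$\Gamma$. By Remark~\ref{r-adj}(2), up to principal divisors they restrict to
exactly the divisors $i\mathcal S+j\Gamma$ on $V_\Gamma$, and to exactly the
divisors $i\mathcal E+j\Gamma$ near $\Gamma$ on $F$, where $i,j\in\Z$. From now
on, $\psi$ is defined using $\mathcal E$.

By (\ref{e-cy}) and $y_2\ne0$, both $\mathcal E$ and $D_F$ are numerically
proportional to $\Gamma$. For $(i,j)\in\Q^2$, let $y$ be the unique number with
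$$U=i\mathcal E+j\Gamma+yD_F\equiv0.$$
Let $o_l=o_l(i,j)$ be the coefficient of $C_l$ in the pull-back of $U$. These
are linear forms, and $o_0=j$. If $i\in\Z$, then $U\cdot C_l=0$ gives
$$o_{l-1}+(C_l^2)o_l+o_{l+1}\in\Z\qquad(1\le l\le n).$$
Therefore
$$\Lambda:=\{i,o_0,o_1\in\Z\}=\{i,o_n,o_{n+1}\in\Z\}.$$
For $i,o_0\in\Z$, the equation $U\cdot\Gamma=0$ says that $\psi(i,o_0)=-o_1$
modulo $\Z$. So $\Lambda$ has covolume $\nu$ in the coordinates $(i,o_0)$.
Likewise $\psi'(i,o_{n+1})=-o_n$ modulo $\Z$, because $\widetilde D$ meets
$\Gamma'$ only at $P'$. So $\Lambda$ has covolume $\nu'$ in the coordinates
$(i,o_{n+1})$.

Put $s=\Gamma^2$ on $F$ and $s'=-\Gamma'^2$ on $\widetilde F$. For $i=0$ we
have $y=-js/d$ and $o_{n+1}=yd'/s'$. Thus $\nu'/\nu=sd'/(s'd)$. Finally,
$D_F^2=d^2/s$ and $\widetilde D^2=d^2/s-d'^2/s'$. These three equations give
(\ref{e-nu}).

\step{4} We show that $\widetilde D^2<0$. By (\ref{e-nu}), this contradicts the
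maximality of $\nu d$ and completes the proof.

For rational $t<c$ close to $c$, put
$\Omega_t=\Gamma+\Gamma'+B_F+t\widetilde D$ on $\widetilde F$. This pair is plt
along $\Gamma$, and
$-(K_{\widetilde F}+\Omega_t)\equiv(c-t)\widetilde D$. If $\widetilde D^2>0$,
this divisor is nef and big. That contradicts the connectedness theorem.

If $\widetilde D^2=0$, then $\widetilde D$ is nef and
$K_{\widetilde F}\cdot\widetilde D<0$. By Riemann--Roch, there is an effective
$G\sim_\Q\widetilde D$ not containing $\widetilde C$, and hence disjoint from
it. Outside $\widetilde C$, the pair $(\widetilde F,\Omega_c)$ is plt. So for
$t$ close to $c$, the boundary $\Omega_t+(c-t)G$ is lc and is plt along
$\Gamma$. Its log canonical divisor is numerically trivial, and $\Gamma'$ is an
lc place. By the strict inequality in Step 2, its crepant transform on $E^n$ is
at least $\Gamma+\Delta_E$. Lemma~\ref{l-extend} makes $E$ extendable, a
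contradiction.
\end{proof}

\section{Minimal model program for log canonical threefolds}

Throughout this section, $(X,\Delta)$ and $\pi:X\to T$ satisfy (D3).

\subsection{Abundance theorem}

\begin{lem}\label{l-trivial}
In the local case, if $\Delta$ is a $\Q$-divisor and $L=K_X+\Delta\equiv0$,
then $L\sim_\Q0$.
\end{lem}

\begin{proof}
Take a log resolution $W$ on which the maximal ideal of $T$ generates
$\MO_W(-F)$, so that $-F$ is free. Let $\Theta$ be the strict transform of
$\Delta$, modified to have coefficient one along $F$ and along the exceptional
divisors. Then $K_W+\Theta=L+G$, where $G\ge0$ is supported on
$\lfloor\Theta\rfloor$. So all steps of a $(K_W+\Theta)$-MMP are pl, and $L$
descends through them. Let $c$ be the least ratio of the coefficients of $G$
and $F$ along a component of $F$. Take a rational $c^+>c$ below all the other
ratios, and put $N=G-c^+F$.

First perform steps that are trivial on $F$ until none is left. Then $G-sF$ is
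nef for $s\gg0$. Continue with scaling of $-F$ down to $s=c^+$. We reach a
model $Y$ on which $N_Y$ is nef, and all steps have been $N$-negative. On a
common resolution, the pull-back $P$ of $N_Y$ thus satisfies $P\le N$, where we
keep the names $N$ and $F$ for pull-backs from $W$.

Away from the closed fibre, $P\le0$ by the negativity lemma over $X$. Let $s$
be least with $P\le sF$. If $s\ge0$, then $P-sF$ is nef and anti-effective, and
its support omits a component of the connected closed fibre. Hence $P=sF$. This
is impossible, as $N$ has a negative coefficient. So $s<0$.

It follows that $N_Y\ne0$, and that the only components of $G+F$ surviving on
$Y$ are components of $F$ with ratio $c$. Thus $G_Y=cF_Y$, and $-F_Y$ is nef
and non-zero. So $\Supp F_Y$ is the whole closed fibre.

By Remark~\ref{r-generic}, after base change there is $0\le H\sim_\Q-cF$ such
that $(W,\Theta+H)$ is lc. The sub-pair $(W,\Theta-(G-cF)+H)$ has log canonical
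class $L$. So it is crepant to $(Y,\Theta_Y+H_Y)$, which is therefore lc. The
reduced closed fibre of $Y$ is a $\Q$-Cartier part of
$\lfloor\Theta_Y\rfloor$. By Remark~\ref{r-adj}(1) and Theorems~\ref{k-slc} and
\ref{k-sa}(3), $L_Y$ is semi-ample on the closed fibre. We conclude by
Corollary~\ref{c-abund2} and Theorem~\ref{k-sa}(1).
\end{proof}

\begin{thm}\label{t-abundance}
If $\Delta$ is a $\Q$-divisor and $L=K_X+\Delta$ is nef, then $L$ is
semi-ample.
\end{thm}

\begin{proof}
By Corollary~\ref{c-abund2}, we may assume that we are in the local case with
$T$ henselian. Then $L$ is semi-ample over the punctured spectrum.

\step{1} It suffices to prove that $L$ is EWM.

Let $X\to V$ be the associated contraction to an algebraic space. Apply
Lemma~\ref{l-trivial} over the local rings of \'etale charts of $V$ at closed
points. It shows that a multiple of $L$ descends to an invertible sheaf on $V$.
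This sheaf is nef and big on every integral subspace of the closed fibre. So it
is ample by the Nakai--Moishezon criterion \cite[Theorem 3.11]{Kol90}.

\step{2} Suppose that $L$ is not big.

Flatten the fibration defined by $L$ on the generic fibre, and resolve its
base. We obtain a normal birational model $X'\to X$ and an equidimensional
contraction $X'\to Y$, where $Y$ is regular, projective over $T$, and of
dimension at most two. The pull-back of $L$ is $\Q$-linearly equivalent to a
vertical divisor. After subtracting a pull-back from $Y$, we may assume that
this divisor is anti-effective and contains the whole preimage of no prime
divisor. It is nef over $Y$, so it is zero.

Hence $L$ comes from a nef and big divisor $A$ on $Y$. If $\dim Y=1$, then
$Y=T$ and we are done. Otherwise contract the $A$-trivial curves by
Lemma~\ref{l-hensel}. The resulting morphism from $X'$ factors through $X$ by
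rigidity. So $L$ is EWM.

\step{3} Suppose that $L$ is big. We may assume that $(X,\Delta)$ is
$\Q$-factorial and dlt, and that every divisor in the closed fibre on which $L$
is not big lies in $\lfloor\Delta\rfloor$.

Indeed, on a log resolution $W$, give coefficient one to these divisors and to
the exceptional ones. Then $K_W+\Theta=L+G$, where $G\ge0$ is supported on
$\lfloor\Theta\rfloor$ and $L$ is big on no component of $G$. Perform
$L$-trivial $G$-negative steps, which are pl, until none is left. It is enough
to show that $G$ has then been contracted.

Suppose not, and write $L\sim_\Q A+N$ with $A$ ample and $N\ge0$. Then
$\Supp G\subset\Supp N$. Choose $c>0$ so that $N-cG$ is effective and omits a
component $G_0$ of $G$. Then $L-cG$ is big on $G_0$. Define a nef curve class
$\gamma$ on $G_0^n$ as follows. If $G_0$ is not in the closed fibre, take the
fibre class over its image in $T$. Otherwise take $L|_{G_0}$, or an ample class
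if $L|_{G_0}\equiv0$. In each case $L\cdot\gamma=0<(L-cG)\cdot\gamma$. So some
$L$-trivial extremal ray is $G$-negative, a contradiction.

\step{4} In this situation $L$ is EWM.

Write $\mathbb E(L)=E_0\cup E_1$. Here $E_1$ is the union of the
two-dimensional components lying in the closed fibre, and $E_0$ is the union of
the other components. Each component of $E_0$ is a curve, or a surface fibred
in $L$-trivial curves over its image in $T$. So $L|_{E_0}\equiv0$.

By Remark~\ref{r-adj}(1) and Theorem~\ref{k-slc}, $L|_{E_1}$ is semi-ample. Let
$E_1\to Q$ be the associated morphism. The scheme-theoretic image of
$E_0\cap E_1$ in $Q$ is finite. Choose a finite morphism from $Q$ to a
projective space over the residue field that sends this subscheme to
$o=(1:0:\dots:0)$. It glues with $E_0\to\{o\}\times T$ to a morphism
$\mathbb E(L)\to\mathbb P^n_T$. Thus $L|_{\mathbb E(L)}$ is EWM, and
Theorem~\ref{k-sa}(2) applies.
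\end{proof}

\subsection{Contractions and flips}

\begin{thm}\label{t-steps}
Every $(K_X+\Delta)$-negative extremal ray $R$ has a contraction $f:X\to Z$
onto a projective $T$-scheme, with $\rho(Z/T)=\rho(X/T)-1$. If $f$ is
birational, there is a small projective morphism $X^+\to Z$, possibly an
isomorphism, such that $(X^+,\Delta^+)$ is lc and $K_{X^+}+\Delta^+$ is ample
over $Z$.
\end{thm}

The map $X\dashrightarrow X^+$ is what we call a step of the MMP.

\begin{proof}
Write $\Delta$ as a convex combination of nearby lc $\Q$-boundaries $\Delta_j$
with $(K_X+\Delta_j)\cdot R<0$. By Proposition~\ref{p-cone}, some nef Cartier
divisor $L$ vanishes exactly on $R$. For $m\gg0$, the divisor
$mL-(K_X+\Delta_1)$ is ample. So $L$ is semi-ample, by Remark~\ref{r-generic}
and Theorem~\ref{t-abundance}. This gives $f$. As in Lemma~\ref{l-plcont}, a
$\Q$-Cartier divisor that is trivial on $R$ descends to $Z$. This gives the
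Picard number. It also shows that the divisors $K_X+\Delta_j$ are proportional
over $Z$, up to $\Q$-linear equivalence.

To construct $X^+$, we may therefore assume that $\Delta$ is a $\Q$-divisor and
that $Z$ is affine. We use a form of Shokurov's reduction to pl-flips
\cite{Sho}; see also \cite{Bir}. Take a log resolution $W\to Z$, and let
$\Delta_W$ be the strict transform of $f_*\Delta$ plus the reduced exceptional
divisor. After further blow-ups, $K_W+\Delta_W\sim_\Q M\ge0$, where
$M+\Delta_W$ has simple normal crossing support. For $s\ge0$, put
$\Theta_s=\min\{\Delta_W+sM,1\}$, coefficient by coefficient.

For $s\gg0$, the divisor $K_W+\Theta_s$ is equivalent to an effective divisor
supported on $\lfloor\Theta_s\rfloor$. So pl steps make it nef. Now decrease
$s$ to zero through the finitely many intervals on which $\Theta_s$ is linear.
On such an interval $[s_1,s_2]$ we have
$$\Theta_s=\Theta_{s_1}+(s-s_1)C,\qquad K+\Theta_s\sim_\Q(1+s)C+G,$$
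where $G\ge0$ is supported on $\lfloor\Theta_{s_1}\rfloor$. In the
$(K+\Theta_{s_1})$-MMP with scaling of $C$, each ray is positive on $C$ and
trivial on some $K+\Theta_s$. Hence it is negative on $G$, and so it is pl. We
reach a dlt pair $(Y,\Delta_Y)$ with $K_Y+\Delta_Y$ nef over $Z$. By
Theorem~\ref{t-abundance} it has an ample model $X^+$, which is lc.

On a common resolution, consider the pull-back of $K_X+\Delta$ minus that of
$K_Y+\Delta_Y$. It is exceptional and anti-nef over $Z$. So it is effective, and
its support contains the fibre over every point where $f$ is not an
isomorphism. Exceptional divisors of $Y\to Z$ have coefficient one in
$\Delta_Y$, and $(X,\Delta)$ is lc. Hence none of them occurs in this
difference. Thus they all have centres meeting the locus where $f$ is an
isomorphism, and over that locus $Y\to Z$ is crepant. So they are contracted on
$X^+$, and $X^+\to Z$ is small.
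\end{proof}

\subsection{Termination}

\begin{thm}\label{t-term}
Every sequence of steps of a $(K_X+\Delta)$-MMP over $T$ is finite.
Consequently, Theorem~\ref{main} holds in case {\em (D3)}.
\end{thm}

\begin{proof}
We may assume that $T$ is affine and that $\pi$ is surjective. First note that
$\Q$-factorial klt threefolds have terminalisations. Take a log resolution
containing the finitely many exceptional divisors of log discrepancy at most
one. Give these their crepant coefficients, give the other exceptional divisors
coefficient one, and run the MMP, whose steps are pl. In the same way, every lc
threefold has a crepant $\Q$-factorial dlt model.

Suppose that $(X,\Delta)$ is $\Q$-factorial and dlt, and that there is an
infinite sequence. By Theorem~\ref{k-term}, we may assume that it consists of
flips disjoint from $\lfloor\Delta\rfloor$. Replacing $\Delta$ by its
fractional part, we may assume that the pair is klt. Take $\Sigma$ as in
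Proposition~\ref{p-cone} for the first pair of the sequence. All the flips lie
over $\Sigma$, since the first flip over a point $t\notin\Sigma$ would
contradict Proposition~\ref{p-cone}(2).

Let $H$ be an effective principal divisor on $T$ containing $\Sigma$. For small
$\epsilon>0$, the sequence is also an MMP for the klt pair
$(X,\Delta+\epsilon\pi^*H)$. All its flipping curves lie in the boundary. This
contradicts Theorem~\ref{k-term}.

In general, let $X_i\to Z_i\leftarrow X_{i+1}$ be the steps, and let $Y_0$ be a
crepant $\Q$-factorial dlt model of $X_0$. Given $Y_i$, run an MMP on it over
$Z_i$. This terminates by the case just proved, and it is non-empty unless
$X_i\to Z_i$ is an isomorphism. By the negativity lemma, its result $Y_{i+1}$
is a crepant dlt model of $X_{i+1}$. These MMPs concatenate to a
$\Q$-factorial dlt MMP over $T$, which is finite. So the original sequence is
finite.

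The last assertion now follows from Proposition~\ref{p-cone} and
Theorems~\ref{t-abundance} and \ref{t-steps}.
\end{proof}

\end{document}
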